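# Invariant monotone couplings of determinantal measures, without soficity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\le K'$ be positive contractions on $\ell^2(E)$, with $E$ countable. We prove that their determinantal measures have a monotone coupling that is invariant under every permutation of $E$ preserving both measures. In particular, the wired and free uniform spanning forests of every connected locally finite graph have an automorphism-invariant monotone coupling. This answers a question of Benjamini, Lyons, Peres and Schramm, which Lyons and Thom had settled in the sofic case. For finite $E$ we also give an explicit, exact monotone coupling, as asked for by Lyons.

## 1. Introduction

We identify subsets of a countable set $E$ with elements of $\{0,1\}^E$. For an operator $0\le K\le I$ on $\ell^2(E)$, the determinantal measure $\mathbf P^K$ is defined by
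$$\mathbf P^K(A\subseteq X)=\det (K_{uv})_{u,v\in A}\qquad(A\subseteq E\text{ finite}).$$
A coupling $(X,X')$ is *monotone* if $X\subseteq X'$ almost surely. It is *invariant* under a permutation $\gamma$ of $E$ if $(\gamma X,\gamma X')$ has the same law as $(X,X')$.

### Previous results

If $K\le K'$, then $\mathbf P^{K'}$ stochastically dominates $\mathbf P^K$. This is due to Lyons [12] and Borcea, Brändén and Liggett [3], building on Feder and Mihail [10]. The main example is the pair formed by the wired and free uniform spanning forests, WSF and FSF.

The resulting monotone coupling comes from Strassen's theorem, so it is neither explicit nor necessarily symmetric. This leaves two problems.

**Invariance.** Benjamini, Lyons, Peres and Schramm [2] asked whether WSF and FSF have an invariant monotone coupling; see also [14, Chapter 10].

- For amenable groups, averaging gives one.
- Bowen [4] constructed one for Cayley graphs of residually amenable groups.
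- Lyons and Thom [15] proved the best result known to us. They obtained invariant monotone couplings for all ordered equivariant kernels on finitely generated sofic groups, and analogous results for sofic unimodular random graphs.

The method of [15] needs approximation by finite graphs. It therefore excludes nonunimodular graphs and nonsofic unimodular networks, which exist by [5]. No general principle can fill this gap: Mester [16] found stochastically ordered invariant processes on a Cayley graph that have no invariant monotone coupling.

**Explicitness.** Lyons [13, §2.4] asks for a natural or explicit monotone coupling of the measures of two nested subspaces. Lupu [11, §7] gives explicit couplings for certain one-dimensional processes, and notes that none is known in general for spanning trees of finite graphs. For independent Bernoulli variables conditioned on consecutive sums, an explicit coupling is due to Broman, van de Brug, Kager and Meester [6, Lemma 2.2].

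### New results

**Theorem A.** *Let $E$ be countable and $0\le K\le K'\le I$. Then $\mathbf P^K$ and $\mathbf P^{K'}$ have a monotone coupling that is invariant under every permutation of $E$ preserving both measures.*

There is no assumption on the symmetry group or on its action.

**Corollary B.**

1. *On every connected locally finite graph $G$, WSF and FSF have an $\operatorname{Aut}(G)$-invariant monotone coupling.*
2. *On every unimodular random rooted graph, they have a unimodular monotone coupling.*

**Corollary C.** *Let $K,K'$ be positive contractions, not necessarily ordered, that commute with a group $\Gamma$ of permutations of $E$. Then $\mathbf P^K$ and $\mathbf P^{K'}$ have a $\Gamma$-invariant coupling with*
$$\mathbb P(X_e\ne X'_e)\le \langle |K-K'|\,\mathbf 1_e,\mathbf 1_e\rangle\qquad\text{for every }e\in E.$$

Thus, on every countable group, Ornstein's $\bar d$-distance between invariant determinantal measures is at most the distance between their equivariant kernels in the von Neumann trace norm. Equality holds for ordered kernels.

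Theorem A follows from a statement that does not involve determinants. Given a probability measure $\mu$ on $\{0,1\}^E$ and a finitely supported *field* $g\in\mathbb R^E$, define the tilted measure and its marginals by
$$\mu^g(dx)\propto e^{\sum_u g_ux_u}\mu(dx),\qquad m_e(g)=\mu^g(x_e=1).$$
Primes denote the same objects for a second measure $\mu'$. Write $\mu\trianglelefteq\mu'$ if $m_e(g)\le m'_e(g)$ for all $e$ and all finitely supported $g$. Say that $\mu$ satisfies (N) if, under every $\mu^g$ and for every $e$,
$$\operatorname{Cov}(x_e,x_u)\le0\quad(u\ne e),\qquad \sum_{u\ne e}|\operatorname{Cov}(x_e,x_u)|\le\operatorname{Var}(x_e).\tag{N}$$

**Theorem D.** *If $\mu$ and $\mu'$ satisfy (N) and $\mu\trianglelefteq\mu'$, then they have a monotone coupling that is invariant under every permutation of $E$ preserving both.*

For finite $E$, a short algorithm gives an exact coupling. Suppose that $\mu\trianglelefteq\mu'$ and that $\mu'$ is supported on sets of one size.

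> **Algorithm.** Put $p_e=\mu(x_e=1)$, $p'_e=\mu'(x_e=1)$ and $U=\{e:0<p'_e<1\}$.
>
> 1. If $U=\varnothing$, output $X\sim\mu$ and the unique set $X'$ in the support of $\mu'$.
> 2. Otherwise choose $e\in U$ with probability proportional to
> $$\frac{p'_e(1-p'_e)}{p'_e-p_e}.$$
> If some of these denominators vanish, choose uniformly among the corresponding $e\in U$.
> 3. Sample $b\sim\operatorname{Bernoulli}(p_e)$, condition **both** measures on $x_e=b$, and repeat.

**Theorem E.** *The algorithm outputs a monotone coupling of $\mu$ and $\mu'$. For any $0\le K\le K'\le I$ on a finite set $E$, it yields an exact monotone coupling of $\mathbf P^K$ and $\mathbf P^{K'}$, after an explicit dilation if $K'$ is not a projection. The sampling takes $O(|E|^3)$ arithmetic operations.*

### The idea

A related mechanism appears in [6]. If all the odds of a Bernoulli vector are multiplied by the *same* factor, its law given the number of successes does not change [6, Proposition 1.2]. As a result, stochastic order survives conditioning [6, Proposition 1.3]. With unequal factors the order can fail, and it fails first at the coordinates whose odds were raised least [6, §1.4].

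Our proof uses a control rule. We reveal samples of $\mu$ and $\mu'$ gradually, using common Brownian noise. The two conditional laws are then tilts by fields $h$ and $h'$. We choose which coordinates to observe so that $h'_e-h_e$ stays nearly the same at all unfinished coordinates. Finished coordinates fall behind, but by negative correlation this only helps the others. The rule treats all coordinates alike, which gives invariance.

Revealing one measure through Gaussian noise is Eldan's stochastic localization [9], in the filtering form of [8]. Nam, Sly and Zhang [17] used it to construct factors of i.i.d. We also recall a 2026 announcement, for which we cannot supply a reference, applying it to the FSF and to strongly Rayleigh measures through the Lipschitz property of the posterior mean. We claim no novelty for the one-measure construction. The new ingredient is the schedule that keeps two such processes ordered.

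## 2. A maximum principle

**Lemma 2.1.** *Determinantal measures satisfy (N), and $K\le K'$ implies $\mathbf P^K\trianglelefteq\mathbf P^{K'}$.*

*Proof.* Let $F$ be a finite set containing $e$ and the support of $g$. The marginal of $\mathbf P^K$ on $F$ is determinantal with the compressed kernel, and compression preserves order. So it suffices to treat finite $E$; the infinite sum in (N) is then handled by letting $F\uparrow E$. By continuity we may also assume $\|K\|,\|K'\|<1$.

Put $J=(I-K)^{-1}-I$. Then $\mathbf P^K(X=A)$ is proportional to $\det(J_{uv})_{u,v\in A}$ [13, §2.3]. With $D=\operatorname{diag}(e^{g_u/2})$, the tilted measure is therefore determinantal with kernel
$$K^g=I-(I+DJD)^{-1}.$$
Inversion reverses the order of positive definite matrices, so $K\mapsto K^g$ preserves order. Since $m_e(g)=K^g_{ee}$, this proves the second claim.

Under the tilted measure, $\operatorname{Cov}(x_e,x_u)=-|K^g_{eu}|^2$ for $u\ne e$. Also
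$$\sum_u\operatorname{Cov}(x_e,x_u)=\big(K^g-(K^g)^2\big)_{ee}\ge0.$$
These two facts give (N). ∎

Hence Theorem D implies Theorem A.

*Remark.* Condition (N) also holds whenever all finite marginals are strongly Rayleigh. That class is closed under tilting and has nonpositive pair covariances. Each member is a marginal of a strongly Rayleigh measure on sets of one size [3, Theorem 4.2], and in such an extension every row of the covariance matrix sums to zero.

Until the end of Section 4, let $\mu,\mu'$ be as in Theorem D.

**Lemma 2.2.** *Let $g,g'$ be finitely supported.*

*(a) We have $|m_e(g)-m_e(g')|\le\frac12\|g-g'\|_\infty$, and likewise for $m'$.*

*(b) If $s\ge0$ and $g'_u-g_u\le s$ for all $u$, then*
$$m'_e(g')-m_e(g)\ge-\tfrac14\big(s-(g'_e-g_e)\big).$$

*Proof.* The partial derivative $\partial m_e/\partial g_u$ is $\operatorname{Cov}(x_e,x_u)$ under $\mu^g$. By (N), the absolute values of these derivatives sum to at most $2\operatorname{Var}(x_e)\le\frac12$. This proves (a).

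For (b), let $F$ be a finite set containing $e$ and both supports. By (N), $m'_e$ is nondecreasing in the direction $\mathbf 1_F$. Thus
$$m_e(g)\le m'_e(g)\le m'_e(g+s\mathbf 1_F).$$
Now lower the coordinates of $g+s\mathbf 1_F$ one at a time to reach $g'$. Lowering a coordinate $u\neq e$ cannot decrease $m'_e$. Coordinate $e$ is lowered by $s-(g'_e-g_e)$, and $\partial m'_e/\partial g_e\le\frac14$. ∎

## 3. Observing one measure on an adapted schedule

Fix $\delta>0$, an integer $N\ge 1$, and an exhaustion $\mathcal F$ of $E$ by finite sets $F_n\uparrow E$. A *path* is a map $h:[0,N\delta]\to\mathbb R^E$ with continuous coordinates and $h(0)=0$. *Step $k$* is the time interval $[k\delta,(k+1)\delta)$.

### The drift

We need marginals under fields of infinite support. Because the schedule will depend on infinitely many earlier observations, we take the infinite-volume limit separately for each step.

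For $t$ in step $k$, put $t_j=j\delta$ for $0\le j\le k$, and $t_{k+1}=t$. For $\mathbf n=(n_0,\dots,n_k)$, define
$$h^{\mathbf n}(t)=\sum_{j=0}^k\big(h(t_{j+1})-h(t_j)\big)\mathbf 1_{F_{n_j}}$$
and
$$M_e(h,t)=\limsup_{n_k\to\infty}\cdots\limsup_{n_0\to\infty}\,m_e\big(h^{\mathbf n}(t)\big).\tag{1}$$
The limit in $n_0$ is taken first. The function $M_e$ is Borel, takes values in $[0,1]$, and depends only on the path up to time $t$. Define $M'_e$ from $\mu'$ in the same way.

**Lemma 3.1.** *Let $h,h'$ be paths.*

*(a) We have $|M_e(h,t)-M_e(h',t)|\le\frac12\sup_{r\le t}\|h(r)-h'(r)\|_\infty$, and likewise for $M'$.*

*(b) If $h'_u(r)-h_u(r)\le s$ for all $u$ and all $r\le t$, then*
$$M'_e(h',t)-M_e(h,t)\ge-\tfrac14\big(s-(h'_e(t)-h_e(t))\big).$$

*Proof.* In (1), only tuples with $n_0\ge\dots\ge n_k$ and $e\in F_{n_k}$ matter. For such a tuple the sum telescopes at each coordinate, giving $h^{\mathbf n}_u(t)=h_u(t_{j(u)})$. The index $j(u)\in\{0,\dots,k+1\}$ depends only on $u$ and $\mathbf n$, and $j(e)=k+1$.

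Apply Lemma 2.2 to $h^{\mathbf n}(t)$ and $h'^{\,\mathbf n}(t)$, and take the successive upper limits. In (b), the condition $s\ge0$ follows by taking $r=0$. ∎

### The equation

A *schedule* is a family $a_e(k)\in\{0,1\}$, for $e\in E$ and $0\le k<N$, in which $a_e(k)$ is a Borel function of an input path $w$ restricted to $[0,k\delta]$. Write $a_e(t)=a_e(k)$ during step $k$, and
$$\tau_e(t)=\int_0^ta_e(r)\,dr.$$
The schedule has *total time $T$* if $\tau_e(N\delta)=T$ for every $e$ and every input $w$.

Consider the equation
$$h_e(t)=\int_0^ta_e(r)\big(M_e(h,r)-\tfrac12\big)\,dr+\int_0^ta_e(r)\,dw_e(r).\tag{2}$$
The last integral is a finite sum of increments of $w_e$.

For every $w$, equation (2) has a unique solution. To see this, start Picard iteration from the last term. The drift is bounded, so successive iterates differ by a bounded amount, uniformly in $e$. Lemma 3.1(a) then gives convergence uniformly in $e$ and $t$. Any two solutions also differ by a bounded amount, so they coincide by Gronwall's inequality. The iteration shows that $h|_{[0,t]}$ is a Borel function of $w|_{[0,t]}$.

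**Lemma 3.2.** *Let the schedule have total time $T$. Let $h$ solve (2) with input a family $W=(W_e)$ of independent standard Brownian motions.*

*(a) The vector $h(N\delta)$ has the law of*
$$\big(T(X_e-\tfrac12)+\sqrt T\,Z_e\big)_{e\in E},$$
*where $X\sim\mu$ and the $Z_e$ are independent standard normals, independent of $X$.*

*(b) Let $\widetilde M$ be defined by (1) using another exhaustion. Almost surely, $M_e(h,t)=\widetilde M_e(h,t)$ for all $e$ and almost all $t$.*

*Proof.* Since $h$ is a function of $W$, it suffices to prove both statements for one realization of $W$. We construct one from a sample $X\sim\mu$ and an independent family $B$ of independent standard Brownian motions.

**Construction.** Define, one step at a time,
$$h_e(t)=\int_0^ta_e(r)\big[(X_e-\tfrac12)\,dr+dB_e(r)\big],\tag{3}$$
$$W_e(t)=B_e(t)+\int_0^ta_e(r)\big(X_e-M_e(h,r)\big)\,dr.\tag{4}$$
Here $a(k)$ is evaluated on the already constructed path $W|_{[0,k\delta]}$. Substituting (4) into (3) shows that $h$ solves (2) with input $W$.

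Let $Y_e(t)=B_e(t)+\tau_e(t)X_e$, and let $(\mathcal G_t)$ be the filtration generated by $Y$. We have
$$dh_e=a_e\,(dY_e-\tfrac12dt),\qquad dW_e=dY_e-a_eM_e(h,t)\,dt.$$
By induction over the steps, $a$, $h$ and $W$ are adapted to $(\mathcal G_t)$. Also $\mathcal G_t\subseteq\sigma(X,B|_{[0,t]})$.

**The posterior.** Let $\nu_t$ be the conditional law of $X$ given $\mathcal G_t$. Fix $t\in[k\delta,(k+1)\delta]$. Given $\mathcal G_{k\delta}$, the vector $a(k)$ is known, and the later increments of $B$ are independent Brownian motions, independent of $X$.

Given also $X=x$, the likelihood of the increments of $Y_u$ on $[k\delta,t]$, relative to Wiener measure, is
$$\exp\Big(a_u(k)x_u\big[Y_u(t)-Y_u(k\delta)-\tfrac12(t-k\delta)\big]\Big)=\exp\big(x_u[h_u(t)-h_u(k\delta)]\big).$$
This is the Cameron–Martin formula, using $(a_u(k)x_u)^2=a_u(k)x_u$.

By Bayes' formula, conditioning on these increments for all $u\in F_n$ tilts $\nu_{k\delta}$ by the field $(h(t)-h(k\delta))\mathbf 1_{F_n}$. Martingale convergence, applied to the countably many cylinder events, gives
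$$\nu_t=\lim_{n\to\infty}(\nu_{k\delta})^{(h(t)-h(k\delta))\mathbf 1_{F_n}}\quad\text{weakly, almost surely.}$$

Tilting by a fixed finitely supported field is weakly continuous, and successive tilts add their fields. Since $\nu_0=\mu$, induction on $k$ shows that $\nu_t$ is the iterated limit of $\mu^{h^{\mathbf n}(t)}$, in the order used in (1). Therefore, for each $t<N\delta$,
$$M_e(h,t)=\mathbb E[X_e\mid\mathcal G_t]\quad\text{almost surely.}\tag{5}$$
The same argument applies to the same process $h$ with any other exhaustion. So (5) also holds for $\widetilde M$.

**$W$ is Brownian.** The process $W_e$ is continuous and adapted to $(\mathcal G_t)$. Increments of $B_e$ after time $s$ have mean zero given $\mathcal G_s$. By (5), the integrand in (4) at time $r$ has mean zero given $\mathcal G_r$. Hence $W_e$ is a $(\mathcal G_t)$-martingale.

Each coordinate of $W-B$ has finite variation, so $W$ has the same quadratic covariations as $B$. By Lévy's characterization, applied to finite subfamilies, the $W_e$ are independent standard Brownian motions. Statement (b) now follows from (5) and Fubini's theorem.

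**The terminal law.** Put $S_e(t)=\int_0^ta_e\,dB_e$. For finitely supported $\theta\in\mathbb R^E$, the sequence
$$\exp\Big(i\sum_e\theta_eS_e(k\delta)+\tfrac12\sum_e\theta_e^2\tau_e(k\delta)\Big),\qquad 0\le k\le N,$$
is a bounded martingale for the filtration $\sigma(X,B|_{[0,k\delta]})$. Since $\tau_e(N\delta)=T$, it follows that
$$\mathbb E\big[e^{i\sum_e\theta_eS_e(N\delta)}\mid X\big]=e^{-T\sum_e\theta_e^2/2}.$$
Thus the $S_e(N\delta)$ are independent $N(0,T)$ variables, independent of $X$. Together with (3), this proves (a). ∎

## 4. Proof of Theorem D

Fix $T>0$. Choose an integer $R$ so large that $\delta=T/R$ satisfies
$$2\delta e^{T/4}\le1.\tag{6}$$
Take $N=R^2$ steps, grouped into rounds $j=1,\dots,R$ of $R$ steps each. Each round lasts time $T$.

Run two copies of (2), with the same input and the same schedule:
$$
\begin{aligned}
dh_e&=a_e\big[(M_e(h,t)-\tfrac12)\,dt+dw_e\big],\\
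dh'_e&=a_e\big[(M'_e(h',t)-\tfrac12)\,dt+dw_e\big].
\end{aligned}\tag{7}
$$
Write $D_e=h'_e-h_e$. The schedule is given by the following rule.

> **Rule.** In a step of round $j$, coordinate $e$ is *active* ($a_e=1$) if and only if, at the start of that step,
> $$\tau_e<T\quad\text{and}\quad D_e\le(j-1)\delta.$$

Solving one step at a time defines $(h,h',a)$ uniquely for every input $w$. Each $a(k)$ is a Borel function of $w|_{[0,k\delta]}$, so $a$ is a schedule in the sense of Section 3.

The noise cancels in $D_e$. Hence $D_e$ is absolutely continuous, and for almost every $t$,
$$\dot D_e=a_e\big(M'_e(h',t)-M_e(h,t)\big),\qquad |\dot D_e|\le a_e.\tag{8}$$
The first three claims below hold for every input.

**Claim 1.** *Up to the end of round $j$, we have $D_e\le j\delta$ for all $e$.*

Initially $D_e=0$, and inactive coordinates do not move. An active step in a round $i\le j$ starts with $D_e\le(i-1)\delta$. By (8), it increases $D_e$ by at most $\delta$.

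**Claim 2.** *At the end of round $j$, each $e$ satisfies $\tau_e=T$ or $D_e>(j-1)\delta$. Moreover, the schedule has total time $T$.*

At the end of each step, $\tau_e$ is a multiple of $\delta$ and is at most $T$. If $e$ is inactive in some step of round $j$, then one of the two alternatives holds at that time. Its state then stays unchanged for the rest of the round. If instead $e$ is active in all $R$ steps, then $\tau_e=T$.

At the end of round $R$, the second alternative and (8) give $\tau_e\ge D_e>T-\delta$. So $\tau_e=T$ in either case.

**Claim 3.** *At all times, $D_e\ge-1$ for all $e$.*

It suffices to consider a round $j$ in which $e$ is active at least once. Define the lag $\ell=j\delta-D_e$, which is nonnegative by Claim 1.

At the start of the round, $\ell\le2\delta$. For $j=1$ this holds because $D_e=0$. For $j\ge2$ it follows from Claim 2 for round $j-1$, because $\tau_e<T$.

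By Claim 1, Lemma 3.1(b) applies throughout the round with $s=j\delta$. Combined with (8), it gives $\dot\ell\le\ell/4$ almost everywhere. The round lasts time $T$, so (6) yields
$$\ell\le2\delta e^{T/4}\le1.$$
Therefore $D_e=j\delta-\ell\ge-1$.

Now take the input to be a family $W$ of independent standard Brownian motions. Write
$$\Phi_{\mathcal F}(W)=\big(h(N\delta),h'(N\delta)\big).$$

**Claim 4.** *For any two exhaustions, $\Phi_{\mathcal F}(W)=\Phi_{\widetilde{\mathcal F}}(W)$ almost surely. The law of $\Phi_{\mathcal F}(W)$ is invariant under every permutation preserving $\mu$ and $\mu'$.*

By Claim 2, Lemma 3.2 applies to $\mu$ with the schedule $a$. It also applies to $\mu'$ with the same schedule. By part (b), the solution built from $\mathcal F$ almost surely satisfies (7) with the drifts built from $\widetilde{\mathcal F}$. It also satisfies the Rule, which does not refer to an exhaustion. Uniqueness gives the first assertion.

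Let $\gamma$ preserve both measures, acting on vectors by $(\gamma w)_e=w_{\gamma^{-1}e}$. Then $m_{\gamma e}(\gamma g)=m_e(g)$, and likewise for $m'$. Consequently
$$\gamma\Phi_{\mathcal F}(W)=\Phi_{\gamma\mathcal F}(\gamma W)=\Phi_{\mathcal F}(\gamma W)\quad\text{almost surely.}$$
Since $\gamma W$ has the law of $W$, the second assertion follows.

**Conclusion.** Define
$$\xi^T=\{e:h_e(N\delta)>0\},\qquad \xi'^{\,T}=\{e:h'_e(N\delta)>-1\}.$$
By Claim 3, $\xi^T\subseteq\xi'^{\,T}$. By Claim 4, the joint law $\lambda_T$ of these sets is invariant under every permutation preserving $\mu$ and $\mu'$.

By Lemma 3.2(a), $\xi^T$ can be coupled with a sample of $\mu$ so that each coordinate disagrees with probability at most
$$\varepsilon_T=\mathbb P\big(Z\ge\tfrac12\sqrt T-1/\sqrt T\big),\qquad Z\sim N(0,1).\tag{9}$$
The same holds for $\xi'^{\,T}$ and $\mu'$. Since $\varepsilon_T\to0$, the marginals of $\lambda_T$ converge weakly to $\mu$ and $\mu'$ as $T\to\infty$.

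The space $\{0,1\}^E\times\{0,1\}^E$ is compact, so $\lambda_T$ converges weakly to some $\lambda$ along a sequence $T\to\infty$. This limit couples $\mu$ and $\mu'$. It is monotone because $\{(x,x'):x\subseteq x'\}$ is closed. Every permutation acts continuously, so $\lambda$ inherits all the invariances common to the $\lambda_T$. This proves Theorem D, and hence Theorem A. ∎

## 5. Proofs of the corollaries

**Proof of Corollary B.** Orient the edges arbitrarily. By the transfer current theorem [7] and its infinite-volume form [2], WSF and FSF are determinantal. Their kernels are the orthogonal projections onto $\bigstar$ and $\diamondsuit^\perp$, where $\bigstar$ is the closed span of the vertex stars and $\diamondsuit$ is the closed span of the finite cycles. We have $\bigstar\subseteq\diamondsuit^\perp$, and both measures are $\operatorname{Aut}(G)$-invariant. Theorem A gives part 1.

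For part 2, let $(G,o)$ be unimodular. We use the standard facts that unimodularity is preserved by adding i.i.d. marks, by Borel re-marking rules that are isomorphism-invariant and do not use the root, and by weak limits [1].

Attach independent Brownian motions $W_e$ to the edges, and fix $T$ and $R$. For each edge $e$, compute the mark $(\xi^T_e,\xi'^{\,T}_e)$ as in Section 4, using the exhaustion by balls around $e$.

This mark is a Borel function of the isomorphism class of $(G,e,W)$. Indeed, the cylinder probabilities of both forests are limits of finite-graph quantities, and the construction uses only Borel operations and countable limits. So the marked graph is unimodular.

There are countably many edges. By Claim 4, these marks almost surely all agree with those computed from one fixed exhaustion. Given $G$, they therefore have law $\lambda_T$.

The law of $(G,o)$ is fixed and the marks lie in a finite set, so the laws of the marked graphs are tight. Any subsequential limit as $T\to\infty$ is unimodular and monotone. The bound (9) does not depend on $G$, so the two marginals of the limit are $(G,o,\mathrm{WSF})$ and $(G,o,\mathrm{FSF})$. ∎

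**Proof of Corollary C.** First suppose that $\eta I\le K,K'\le(1-\eta)I$ for some $\eta>0$. Write $K'-K=\Delta_+-\Delta_-$ for the decomposition into positive and negative parts. Both parts commute with $\Gamma$ and have norm at most $1$.

Take an integer $n\ge1/\eta$, and put
$$K_j=K+\tfrac jn(K'-K),\qquad K_j^+=K_j+\tfrac1n\Delta_+.$$
These are positive contractions commuting with $\Gamma$. For $0\le j<n$,
$$K_j^+-K_j=\tfrac1n\Delta_+\ge0,\qquad K_j^+-K_{j+1}=\tfrac1n\Delta_-\ge0.$$

Theorem A gives an invariant monotone coupling for each consecutive pair in the sequence $K_0,K_0^+,K_1,K_1^+,\dots,K_n$. Glue these couplings into a Markov chain. Its law is determined by the laws of consecutive pairs, so it is $\Gamma$-invariant.

In a monotone coupling, the probability of disagreement at $e$ is the difference of the two diagonal entries at $e$. Summing along the chain gives
$$\mathbb P(X_e\ne X'_e)\le(\Delta_+)_{ee}+(\Delta_-)_{ee}=\langle|K-K'|\mathbf 1_e,\mathbf 1_e\rangle.$$

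In general, apply this to $\eta I+(1-2\eta)K$ and $\eta I+(1-2\eta)K'$, and take a subsequential weak limit as $\eta\downarrow0$. ∎

## 6. Proof of Theorem E

We use induction on $|U|$. If $U=\varnothing$, then $X'$ is deterministic. Every $e\notin X'$ has $p_e\le p'_e=0$, so $X\subseteq X'$ almost surely.

Suppose that $U\ne\varnothing$, and let $\pi_e$ be the probability of choosing $e$. In both cases of step 2, there is a constant $c\ge0$ such that
$$\pi_e\,\frac{p'_e-p_e}{p'_e(1-p'_e)}=c\qquad\text{for all }e\in U.\tag{10}$$

The chosen event $\{x_e=b\}$ has positive probability under both measures. Conditioning on it is the limit of tilting with $g_e\to+\infty$ or $g_e\to-\infty$, so the conditioned measures are again ordered by $\trianglelefteq$. The second is still supported on sets of one size, and $U$ has strictly decreased. By induction, the remaining iterations produce a monotone coupling of the conditioned measures.

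It remains to identify the marginals. The law of $X$ is
$$\sum_e\pi_e\sum_b\mu(x_e=b)\,\mu(\,\cdot\mid x_e=b)=\mu.$$
By (10), the density of the law of $X'$ with respect to $\mu'$ is
$$\sum_{e\in U}\pi_e\Big[x_e\frac{p_e}{p'_e}+(1-x_e)\frac{1-p_e}{1-p'_e}\Big]=1-c\sum_{e\in U}(x_e-p'_e).$$
Under $\mu'$, the total size and the coordinates outside $U$ are deterministic. So the last sum vanishes and $X'\sim\mu'$. This cancellation is the infinitesimal form of the principle from [6] that a common tilt does not change a fixed-size law.

Now let $0\le K\le K'\le I$. If $K'$ is a projection, then $\mathbf P^{K'}$ is supported on sets of one size, and the algorithm applies by Lemma 2.1.

Otherwise, put $C=K'^{-1/2}KK'^{-1/2}$, using the pseudoinverse. Then $0\le C\le I$ and $K=K'^{1/2}CK'^{1/2}$. Define the isometry
$$V=\begin{pmatrix}K'^{1/2}\\(I-K')^{1/2}\end{pmatrix}:\ell^2(E)\to\ell^2(E\sqcup E).$$
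We have $VCV^*\le VV^*$, and $VV^*$ is a projection. The upper left blocks of these two operators are $K$ and $K'$. Run the algorithm for this pair, and restrict the output to the first copy of $E$.

Finally, conditioning a determinantal measure on $x_e=b$ replaces its kernel on the other coordinates by
$$K_{uv}-\frac{K_{ue}K_{ev}}{K_{ee}-1+b}.$$
The algorithm needs $O(|E|)$ such updates, including those for sampling $X$ one coordinate at a time in step 1. Each update costs $O(|E|^2)$ operations. ∎

## 7. What remains open

For infinite $E$, our coupling is a subsequential weak limit of monotone factors of i.i.d. We do not prove that the limit is unique, or that it can itself be chosen to be a factor of i.i.d.
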